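\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[subsection]
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\V}{\mathbb{V}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Lie}{\operatorname{Lie}}
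\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\vol}{\operatorname{vol}}

\title{The Fourier transform of special cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Fourier duality, in Chow groups, between the loci of homomorphisms $X_1\to X_2$ and the loci of homomorphisms $X_2\to X_1$ in families of isoclinic $p$-divisible groups. It gives the local modularity of special cycles on the reduced loci of unramified unitary Rapoport--Zink spaces, for every signature, every degree of polarization and every prime, and also in the GSpin and Siegel cases. The proof is purely local. It combines a deformation-theoretic formula for the equations of special cycles with a rational equivalence on an Artin--Schreier--Witt cover.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Kudla conjectured that generating series of special cycles on Shimura varieties are modular with values in Chow groups. In cohomology this is the theorem of Kudla and Millson \cite{KM90}, which holds in every signature. The known results in Chow groups, such as \cite{HM}, mostly concern cycles that are built from special divisors.

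On a Rapoport--Zink space the special cycles $\Z(x)$ of Kudla and Rapoport \cite{KR11} are indexed by a $p$-adic vector space. Modularity then becomes the assertion that $x\mapsto\Z(x)$ is an eigenfunction of the Fourier transform. Li and Zhang proved this \emph{local modularity}, for intersection numbers, in the unitary case of signature $(1,n-1)$ \cite[\S6]{LZ22a} and in the GSpin case \cite{LZ22b}. It is a main geometric input to their proofs of the Kudla--Rapoport conjecture and its orthogonal analogue. Variants at bad reduction appear in \cite{Zha} and \cite{HLSY}.

These proofs compute intersection numbers with explicit cycles in the Bruhat--Tits strata. To reach all cycles, Li and Zhang prove the Tate conjecture for the strata. In general signature no comparable description of the reduced locus is available, and the cycles $\Z(x)$ are no longer divisors.

We start instead from a formula that B.~Zhu used to prove the regularity of difference divisors \cite[\S5.2]{Zhu}. It expresses the order of the equation of $\Z(x)$ at an unramified point through the crystalline realization of $x$. We prove a counterpart in characteristic $p$, valid in every codimension, and deduce local modularity from it.

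\subsection{Main results}
Let $p$ be any prime and let $\F=\overline{\F}_p$. Let $Y$ be a connected separated scheme of finite type over $\F$. Let $X_1,X_2$ be $p$-divisible groups over $Y$, with quasi-isogenies to constant groups $\X_1,\X_2$ that are isoclinic of the same slope. For example, $Y$ may be a closed subscheme of the reduced locus of a basic Rapoport--Zink space.

Let $\V\subset\Hom(\X_1,\X_2)[1/p]$ be a space of special quasi-homomorphisms (Definition \ref{def-special}). It may be the whole space, the subspace of $\mathbb{Z}_{p^f}$-linear maps, or the space of special endomorphisms in the GSpin case. Its dual under the trace pairing $\langle\cdot,\cdot\rangle$ is a space $\V'\subset\Hom(\X_2,\X_1)[1/p]$ of the same kind.

For $x\in\V$ let $\Z(x)\subset Y$ be the locus where $x$ is a homomorphism. It has an obstruction bundle $N$, whose rank we call $r$. For a $d$-cycle $\alpha$ on $Y$ we therefore have a virtual intersection $[\Z(x)]\cap\alpha\in\CH_{d-r}(Y)$ (\S\ref{sec-classes}). The same holds for $y\in\V'$, with the same $r$.

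Fix a character $\psi$ of $\Qp$ with kernel $\Zp$, and a Haar measure $dx$ on $\V$. The Dieudonn\'e modules define a lattice $M$, which has a volume $\vol(M)$ (\S\ref{sec-special}).

\begin{theorem}\label{main}
For every cycle $\alpha$ on $Y$, the function $x\mapsto[\Z(x)]\cap\alpha$ on $\V$ is locally constant and compactly supported. For all $y\in\V'$ we have, in $\CH_*(Y)$,
\[
\int_{\V}\psi(\langle x,y\rangle)\,[\Z(x)]\cap\alpha\;dx=(-1)^r\vol(M)\,[\Z(y)]\cap\alpha .
\]
\end{theorem}

A polarization identifies $\V'$ with $\V$. We then use the self-dual measure, and denote the Fourier transform by a hat.

\begin{theorem}\label{main-rz}
Let $Y\to\N$ be a morphism to one of the following basic Rapoport--Zink spaces. The identities below hold after capping with any cycle on $Y$.
\begin{itemize}
\item[(i)] Let $\N$ be the unitary space for $\mathbb{Q}_{p^2}/\Qp$ of signature $(r,s)$, with a polarization of degree $p^{2t}$. Let $\mathcal{Y}(x)$ be the locus where the adjoint of $x$ is a homomorphism. Then
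\[
\widehat{[\Z]}=(-1)^rp^{-t}\,[\mathcal{Y}].
\]
In particular $\widehat{[\Z]}=(-1)^r[\Z]$ at hyperspecial level.
\item[(ii)] Let $p>2$ and let $\N$ be a GSpin space of self-dual level. Then $\widehat{[\Z]}=-[\Z]$.
\item[(iii)] Let $\N$ be the product of the Siegel spaces of genera $g_1$ and $g_2$ with principal polarizations. Let $\V$ be the space of all quasi-homomorphisms between the two framing objects. Then $\widehat{[\Z]}=(-1)^{g_1g_2}[\Z]$.
\end{itemize}
For the cycles attached to $m$-tuples of vectors, the same identities hold on $\V^m$ with the constant raised to the power $m$.
\end{theorem}

\begin{example}
The following cases illustrate the constants in (i). They are not used in the proofs.
\begin{itemize}
\item[(a)] Let $(r,s)=(1,2)$ and $t=0$. Let $Y$ be the Fermat curve attached to a vertex lattice $\Lambda$ of type $3$. The degree of $\Z(x)$ on $Y$ is $1-p^2$ for $x\in\Lambda$. It is $1$ for the other vectors of integral norm in $\Lambda^\vee$, and $0$ elsewhere \cite[\S6]{LZ22a}. At $y=0$ the theorem reads
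\[
p^{-3}\bigl(1-p^2+(p^3+1)(p^2-1)\bigr)=-(1-p^2).
\]
\item[(b)] Let $(r,s)=(1,1)$ and $t=1$, so that $\N$ is Drinfeld's half plane. On the projective line attached to a self-dual lattice $\Lambda$, the degrees of $\Z(x)$ and $\mathcal{Y}(x)$ are $1_\Lambda(x)$ and $-p\,1_\Lambda(x)$.
\end{itemize}
\end{example}

\begin{remark}
These results concern cycles on the reduced locus. They fall short of Kudla's conjecture in the Chow group of a whole Shimura variety of general signature, and they say nothing about horizontal cycles.
\end{remark}

\subsection{Strategy and novelty of the proof}
After passing to perfections, the Dieudonn\'e modules give two families of lattices $A\subset B$ with $\sigma A\subset B$ and $B/A=N$. Modulo a small constant lattice they become unipotent group schemes $\bar A\subset\bar B$. Grothendieck--Messing theory shows that the equations of $\Z(x)$ measure the distance from $x$ to $A$ (Proposition \ref{order}). It follows that all the classes $[\Z(x)]$ are pulled back from one class on the Lang cover of $\bar B$ (Proposition \ref{universal}).

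The dual lattices describe the cycles $\Z(y)$ in the same way. We place both constructions on a single Artin--Schreier--Witt cover. The $\psi$-part of its Chow group in codimension $r$ has dimension at most one, so the two classes are proportional (Proposition \ref{duality}). Restricting this relation to a section gives Theorem \ref{main}. No stratification, no case of the Tate conjecture and no global input is needed.

The idea of proving modularity by a Fourier transform with Artin--Schreier kernel is due to Feng, Yun and Zhang \cite{FYZ}, for shtukas over function fields. Feng and Khan \cite{FK} carried it to Chow groups. The duality of the complexes $1-\sigma:A\to B$ is the one underlying Milne's flat duality for surfaces \cite{Mil76}. For families of Witt vector lattices we follow Bhatt and Scholze \cite{BS17}. What is new here is the comparison with special cycles on Rapoport--Zink spaces, with their multiplicities, and the direct argument with cycles that gives the exact constant.

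\subsection{Applications}
We state two consequences in the unitary case of signature $(r,s)$ with $t=0$. Put $n=r+s$.

\subsubsection{Generating series}
\begin{corollary}\label{weil}
For every $m\geq1$ and every cycle $\alpha$ on $Y$, the function $\mathbf{x}\mapsto[\Z(\mathbf{x})]\cap\alpha$ on $\V^m$ is fixed by $\mathrm{U}(m,m)(\Zp)$ in the Weil representation attached to $\psi$ and an unramified splitting character.

Consequently, let $V$ be a positive definite hermitian space over an imaginary quadratic field, with $V_p\simeq\V$. Let $\phi^p$ be a Schwartz function on $V(\Aff_f^p)^m$. Then
\[
\sum_{\mathbf{x}\in V^m}\phi^p(\mathbf{x})\,\bigl([\Z(\mathbf{x})]\cap\alpha\bigr)\,q^{(\mathbf{x},\mathbf{x})}
\]
is a hermitian modular form of weight $n$ and of level prime to $p$, with values in $\CH_*(Y)$.
\end{corollary}

Under $p$-adic uniformization, series of this form are the restrictions of Kudla's generating series to the supersingular locus (cf.\ \cite[\S6]{KR14}). Local constancy alone gives modularity with some power of $p$ in the level. The corollary removes this power, and so proves all the linear relations that Kudla's conjecture predicts for these restrictions.

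\subsubsection{Reduction to smaller Rapoport--Zink spaces}
The cycle $\Z(x)$ becomes complicated when the norm of $x$ is highly divisible by $p$. If $u$ has unit norm, then $\Z(u)$ is just a Rapoport--Zink space of signature $(r,s-1)$.

\begin{corollary}\label{span}
For every cycle $\alpha$ on $Y$ and every $x\in\V$, the class $[\Z(x)]\cap\alpha$ is a linear combination of classes $[\Z(u)]\cap\alpha$ with $u$ of unit norm. The same holds in the GSpin case.
\end{corollary}

In particular this applies to the difference cycles $[\Z(x)]-[\Z(p^{-1}x)]$ and to the Chern class $c_r(N)=[\Z(0)]$.

\subsection{The structure of the paper}
Special cycles and their classes are defined in \S\ref{sec-cycles}, and their equations are studied in \S\ref{sec-def}. In \S\ref{sec-int} we construct the class from which they are all pulled back. The duality and the main results are proved in \S\ref{sec-fourier}.

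\subsection{Notations}
For a perfect $\F$-algebra $R$, let $W(R)$ be its ring of Witt vectors, with Frobenius $\sigma$ and Teichm\"uller map $[\cdot]$. Put $W=W(\F)$ and $\V_R=\V\otimes_{\Zp}W(R)$. We let $\sigma$ act on $\V_R$ through the second factor.

A \emph{lattice} in $\V_R$ is a finite projective $W(R)$-submodule $A$ with $A[1/p]=\V_R$. Its dual in $\V'_R$ is $A^\vee$. Lattices over a perfect scheme are defined by gluing. The colength of an inclusion of lattices is locally constant on the base.

Chow groups have complex coefficients. Our reference for intersection theory is \cite{Ful98}.

\section{Special cycles on Rapoport--Zink spaces}\label{sec-cycles}

\subsection{The space of special quasi-homomorphisms}\label{sec-special}
Put $\HH=\Hom(\X_1,\X_2)[1/p]$ and $\HH'=\Hom(\X_2,\X_1)[1/p]$. Let $\langle x,y\rangle$ be the trace of $y\circ x$ on the rational Dieudonn\'e module of $\X_1$. This is a perfect pairing $\HH\times\HH'\to\Qp$.

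Let $\Spec R\to Y$ be a morphism with $R$ perfect. Let $D_i$ be the value on $W(R)$ of the covariant Dieudonn\'e crystal of $X_i$ \cite{BBM82}, and let $\Fil D_i$ be the kernel of $D_i\to\Lie X_i$. Frobenius maps $\Fil D_i$ onto $pD_i$.

The groups $\X_i$ are isoclinic of the same slope. Hence the framings identify $\Hom(D_1,D_2)$ with a lattice in $\HH_R$, and conjugation by Frobenius with $\sigma$. Therefore
\begin{equation}\label{fil}
\sigma^{-1}\Hom(D_1,D_2)=\Hom(\Fil D_1,\Fil D_2).
\end{equation}

\begin{definition}\label{def-special}
A \emph{space of special quasi-homomorphisms} is the image $\V$ of a projector $\bpi$ of $\HH$ such that $\bpi\otimes1$ preserves $\Hom(D_1,D_2)$ for every $R$ as above. We let $\V'\subset\HH'$ be the image of the transpose $\bpi'$, and put
\[
M=\bpi\Hom(D_1,D_2),\qquad M'=\bpi'\Hom(D_2,D_1)=M^\vee .
\]
\end{definition}

For $z\in Y(\F)$ and a $\Zp$-lattice $\Lambda\subset\V$ contained in $M_z$, put
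\[
\vol(M)=\vol(\Lambda)\cdot p^{\operatorname{length}(M_z/\Lambda\otimes W)}.
\]
This does not depend on $\Lambda$ or $z$.

\begin{lemma}\label{lattices}
The modules $M\cap\sigma^{-1}M$ and $M'+\sigma^{-1}M'$ are mutually dual lattices, and their formation commutes with base change. The quotients
\[
N=M/(M\cap\sigma^{-1}M),\qquad N'=M'/(M'\cap\sigma^{-1}M')=(M'+\sigma^{-1}M')/\sigma^{-1}M'
\]
are vector bundles of the same rank $r$ on the perfection of $Y$. The bundle $N$ is the summand of $\Hom(\Fil D_1/pD_1,\Lie X_2)$ defined by $\bpi$.
\end{lemma}

\begin{proof}
Locally $D_i=T_i\oplus L_i$ with $\Fil D_i=pT_i\oplus L_i$. For $\bpi=1$, all assertions other than the equality of ranks follow from this and \eqref{fil}. They pass to summands because $\bpi$ commutes with $\sigma$.

At a point $z$, the lattices $M_z$ and $\sigma^{-1}M_z$ have the same volume. So $N_z$ has the same length as $\sigma^{-1}M_z/(M_z\cap\sigma^{-1}M_z)$, which is dual to $N'_z$.
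\end{proof}

\subsection{Special cycles and their classes}\label{sec-classes}
For $x\in\V$, the locus $\Z(x)$ where $x$ is a homomorphism $X_1\to X_2$ is a closed subscheme of $Y$ (cf.\ \cite[Proposition 2.9]{RZ96}).

\begin{definition}
For an integral closed subscheme $Y_0\subset Y$ of dimension $d$, put
\begin{equation}\label{segre}
[\Z(x)]\cap[Y_0]=\bigl\{c(N)\cap s(\Z(x)\cap Y_0,Y_0)\bigr\}_{d-r}\in\CH_{d-r}(Y),
\end{equation}
where $s$ is the Segre class. Extend this linearly to all cycles. For $y\in\V'$ use $N'$ in place of $N$.
\end{definition}

Chern classes of bundles on the perfection act on $\CH_*(Y)$, as recalled in \S\ref{sec-chow}. In the cases below, $\Z(x)$ is locally the zero scheme of a section of the obstruction bundle, and \eqref{segre} is the usual refined intersection product \cite[Proposition 6.1]{Ful98}. It is the class of the derived special cycle (cf.\ \cite{Mad}). When $\Z(x)$ is a Cartier divisor on $\N$, it is the intersection with that divisor.

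\subsection{The unitary, GSpin and Siegel cases}\label{sec-cases}

\subsubsection{The unitary case}
Let $X$ be the universal $p$-divisible group, with its $\mathbb{Z}_{p^2}$-action of signature $(r,s)$ and its polarization of degree $p^{2t}$. Let $\overline{\mathbb{Y}}$ be the principally polarized group of signature $(0,1)$ over $\F$, as in \cite{KR11}.

Take $X_1=\overline{\mathbb{Y}}$ and $X_2=X$, and let $\V$ consist of the $\mathbb{Z}_{p^2}$-linear maps. The projector comes from the idempotent of $\mathbb{Z}_{p^2}\otimes\mathbb{Z}_{p^2}$ that cuts out the diagonal. The bundle $N$ is the eigenbundle of $\Lie X$ of rank $r$.

Taking adjoints, $y\mapsto y^*$, identifies $\V$ with $\V'$. We have $\Z(y^*)=\mathcal{Y}(y)$ and $\langle x,y^*\rangle=\operatorname{Tr}_{\mathbb{Q}_{p^2}/\Qp}(x,y)$, where $(x,y)=y^*\circ x$ is the hermitian form. Under this identification $M\subset M'$ is the map of Dieudonn\'e modules induced by the polarization, which has colength $2t$. Hence $\vol(M)=p^{-t}$ for the self-dual measure.

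\subsubsection{The GSpin case}
Take $X_1=X_2$ to be the universal $p$-divisible group of \cite{HP17}. Take $\bpi$ to be the crystalline projector onto the special endomorphisms \cite[\S4.3]{LZ22b}. Then $\V'=\V$, and the trace pairing is a unit multiple of the bilinear form of $\V$. The lattice $M$ is self-dual and $r=1$.

\subsubsection{The Siegel case}
Take $X_1,X_2$ to be the two universal groups and $\bpi=1$. Then $N=\Lie X_1^\vee\otimes\Lie X_2$ has rank $g_1g_2$. The polarizations identify $(\V',M')$ with $(\V,M)$, and $\Z(y^*)$ with $\Z(y)$.

\medskip
In each case, replacing $X_1$ by $X_1^m$ replaces $\V$, $M$ and $N$ by their $m$-th powers. This defines $[\Z(\mathbf{x})]$ for $\mathbf{x}\in\V^m$.

\section{Deformation theory}\label{sec-def}

In this section $R$ is a perfect valuation ring over $\F$ of rank at most one, with absolute value $|\cdot|$.

\subsection{The distance to a lattice}
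Let $A\subset\V_R$ be a lattice with basis $(e_i)$. Write $v\in\V_R$ as $\sum_{i,j}p^j[v_{ij}]e_i$, and put
\[
\|v\|_A=\max_{i,\;j<0}|v_{ij}| .
\]
Adding an element of $A$ does not change the $v_{ij}$ with $j<0$. Multiplying by $[\theta]$ multiplies every $v_{ij}$ by $\theta$. So, for $\theta\in R$,
\begin{equation}\label{norm}
\|v\|_A\leq|\theta|\iff v\in A+[\theta]\V_R .
\end{equation}
Thus $\|\cdot\|_A$ is independent of the basis and satisfies the ultrametric inequality.

The same coordinates show that $[\theta]$ is injective on $\V_R/A$ when $\theta\neq0$. Applying this to a lattice $B\supset A$, we get for $v\in B$
\begin{equation}\label{norm2}
\|v\|_A\leq|\theta|\iff v\in A+[\theta]B .
\end{equation}

\subsection{Local equations of special cycles}

\begin{proposition}\label{order}
Let $\Spec R\to Y$ be a morphism and let $x\in\V$. Let $\theta\in R$ generate the ideal of $\Z(x)$. Then
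\[
\|x\|_{M\cap\sigma^{-1}M}=\|x\|_{\sigma^{-1}M}=|\theta| .
\]
\end{proposition}

\begin{proof}
Let $A$ be either of the two lattices. Since $\sigma x=x$, over any perfect ring we have $x\in A$ if and only if $x\in M$.

If $\theta=0$, then $x\in M$ and $\|x\|_A=0$. If $\theta$ is a unit, then $x\notin M$ over the residue field by Dieudonn\'e theory, so $\|x\|_A=1$.

Assume $0<|\theta|<1$. The ring $\mathcal{R}=W(R)/[\theta^2]$ is $p$-adically complete and has no $p$-torsion. Since $[\theta]^2=0$ in $\mathcal{R}$, the kernel $(p,[\theta])$ of $\mathcal{R}\to R/\theta$ has divided powers. The value on $\mathcal{R}$ of the crystal of $X_i$ is $D_i\otimes\mathcal{R}$.

Over $R/\theta$ the map $x$ is a homomorphism. It therefore has a crystalline realization in $\Hom(D_1,D_2)\otimes\mathcal{R}$. Some multiple $p^kx$ is a homomorphism over $R$, so this realization agrees with $x$ after inverting $p$. Applying $\bpi$, we obtain
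\[
x=m+[\theta^2]v,\qquad m\in M,\quad v\in\V_R,
\]
where $m$ lifts the crystalline realization.

Modulo $p$ our thickening becomes $R/\theta^2\to R/\theta$, with trivial divided powers. Let $J$ be an ideal between $(\theta^2)$ and $(\theta)$. By Grothendieck--Messing theory \cite[Chapter V]{Mes72}, the map $x$ is a homomorphism over $R/J$ if and only if $m$ preserves the Hodge filtrations modulo $J$. By Lemma \ref{lattices} this means that the image $\bar m\in N$ lies in $JN$. It happens only for $J=(\theta)$. Hence the coordinates of $\bar m$ generate $(\theta)$.

For both choices of $A$ we have $(M+A)/A=N$. So $\|m\|_A=|\theta|$ by \eqref{norm2}. Since $\|x-m\|_A\leq|\theta|^2$, we conclude that $\|x\|_A=|\theta|$.
\end{proof}

\section{Intersection theory on families of lattices}\label{sec-int}

\subsection{Chow groups of perfect varieties}\label{sec-chow}
A \emph{perfect variety} is the perfection $T$ of a separated $\F$-scheme $T_0$ of finite type, which is called a model. We call $T$ \emph{smooth} if it has a smooth model. From now on affine spaces and vector bundles are replaced by their perfections.

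Morphisms, vector bundles and \'etale covers descend to suitable models \cite[\S3]{BS17}. Pushforward along a finite universal homeomorphism is an isomorphism on Chow groups. We use these isomorphisms to define $\CH_*(T)=\CH_*(T_0)$.

Proper pushforward, \'etale pullback and the localization sequence carry over from models. By the projection formula, so do Chern classes, localized Euler classes of sections \cite[\S14.1]{Ful98} and intersection with Cartier divisors.

If $T$ is irreducible, we call any nonzero element of its top Chow group a \emph{fundamental class}. Different models give fundamental classes that differ by powers of $p$, and we shall have to keep track of these powers. We use two further facts.

\begin{itemize}
\item[(C1)] Let $T'\to T$ be a tower of torsors under line bundles. It descends to such a tower over a Frobenius twist of any given model of $T$. So $T'$ is smooth if $T$ is. Flat pullback from the model is an isomorphism on Chow groups, also after any base change.
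\item[(C2)] Let $T$ be smooth of pure dimension $d$, and let $[T]$ be a sum of fundamental classes of its components. For $Z\subset T$ closed, let $\CH^r_Z(T)$ be the group of bivariant classes of degree $r$ for $Z\to T$. Then $\xi\mapsto\xi\cap[T]$ is an isomorphism $\CH^r_Z(T)\simeq\CH_{d-r}(Z)$ \cite[Propositions 17.3.1 and 17.4.2]{Ful98}.
\end{itemize}

A class in $\CH^r_Z(T)$ can be pulled back along any morphism, and multiplied by a locally constant function on $Z$. Pushforward along a finite \'etale map commutes with base change.

\subsection{Quotients of lattices}\label{sec-quot}
Let $L\subset L'$ be lattices over a connected perfect variety $S$. A \emph{flag} between them is a chain of lattices from $L$ to $L'$ whose successive quotients are line bundles on $S$.

\begin{lemma}\label{flags}
A flag exists after a proper surjective base change.
\end{lemma}

\begin{proof}
We use induction on the colength. If it is positive, the finitely presented $\mathcal{O}_S$-module $L'/(L+pL')$ has nonzero fibers. The perfection of its projectivization is proper and surjective over $S$. There the kernel of $L'\to\mathcal{O}(1)$ is a lattice that contains $L$ with smaller colength.
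\end{proof}

Given a flag of length $d$, the functor $R\mapsto L'_R/L_R$ is a commutative group scheme over $S$, and a tower of torsors under line bundles. Locally on $S$, lift generators of the graded pieces to elements $e_1,\dots,e_d$ of the flag. Then
\begin{equation}\label{coord}
\Aff^d_S\longrightarrow L'/L,\qquad(\xi_i)\longmapsto\sum_i[\xi_i]e_i
\end{equation}
is an isomorphism of schemes. It carries multiplication by $v$ to multiplication by $[v]$. We call the $\xi_i$ \emph{Teichm\"uller coordinates}. By \eqref{norm2}, over a valuation ring we have $\|\sum[\xi_i]e_i\|_L=\max|\xi_i|$.

In the same way, a $W$-module $U$ of length $d$ is a perfect variety over $\F$. We write $[U]$ for the fundamental class of the model $\Aff^d$ given by Teichm\"uller coordinates.

This class does not depend on the coordinates. Indeed, let $(\xi_i')$ be another system, and let $q$ be a large power of $p$. The $\xi_i'^{\,q}$ are forms of degree $q$ in the $\xi_i$, and they vanish simultaneously only at the origin. By B\'ezout's theorem they define a map of degree $q^d$. This is also the degree of $(\xi'_i)\mapsto(\xi_i'^{\,q})$.

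A $\sigma$-linear bijection raises the coordinates to the $p$-th power. Therefore
\begin{equation}\label{frob}
\sigma_*[U]=p^d\,[\sigma U].
\end{equation}

\subsection{The universal special cycle}\label{sec-univ}
Let $S$ be smooth and irreducible. A \emph{pair of rank $r$} consists of lattices $A\subset B$ over $S$ such that $\sigma A\subset B$ and $N=B/A$ is a vector bundle of rank $r$.

Fix $\Zp$-lattices $\Lambda_1\subset\Lambda_2$ in $\V$, and regard them also as constant lattices over $S$. We assume that
\[
\Lambda_1\subset A\subset B\subset\Lambda_2,
\]
and that each inclusion has a flag. Put
\[
\Gamma=\Lambda_2/\Lambda_1,\qquad G=\Gamma\otimes W,\qquad\bar A=A/\Lambda_1,\qquad\bar B=B/\Lambda_1 .
\]
Then $\bar A\subset\bar B$ are closed subgroup schemes of $G_S$.

Write $G$ as a product of truncated Witt groups. On the usual model of this product, $\sigma$ has zero differential. Hence $(g,u)\mapsto(g-[u]\sigma g,u)$ is an \'etale endomorphism of $G\times\Aff^1$. It follows that
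\[
\mathcal{P}=\{(g,u)\in G_S\times\Aff^1: g-[u]\sigma g\in\bar B\}
\]
is \'etale over $\bar B\times\Aff^1$, and so is smooth. Its fiber at $u=0$ is $\bar B$. Its fiber at $u=1$ is the Lang cover
\[
P=\{g\in G_S:g-\sigma g\in\bar B\},
\]
a $\Gamma$-torsor over $\bar B$. Each $x\in\Lambda_2$ defines a section $x:S\to P$, which depends only on the image of $x$ in $\Gamma$.

The subvariety $\bar A\times\Aff^1\subset\mathcal{P}$ is closed and irreducible of codimension $r$. Let $e\in\CH^r_{\bar A}(\bar B)$ be the localized Euler class of the tautological section of $N=\bar B/\bar A$. Choose a fundamental class $[\bar B]$, and let $[\mathcal{P}]$ and $[P]$ be the \'etale pullbacks of $[\bar B]\times[\Aff^1]$ and $[\bar B]$. By (C2) there is a unique class
\[
\tilde\eta\in\CH^r_{\bar A\times\Aff^1}(\mathcal{P})\qquad\text{with}\qquad\tilde\eta\cap[\mathcal{P}]=(e\cap[\bar B])\times[\Aff^1].
\]
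It is the only class with this support that restricts to $e$ at $u=0$. So its formation commutes with restriction to a closed point of $S$.

Let $\eta\in\CH^r_{\bar A}(P)$ be its restriction to $u=1$. Over $z\in S(\F)$, with the classes of \S\ref{sec-quot}, we have $e\cap[\bar B_z]=[\bar A_z]$. Hence
\begin{equation}\label{eta}
\eta\cap[P_z]=[\bar A_z],\qquad\text{where }[P_z]=(1-\sigma)^*[\bar B_z].
\end{equation}

\begin{proposition}\label{universal}
Let $x\in\Lambda_2$. Let $S_0$ be an integral model of $S$, and let $Z\subset S_0$ be a closed subscheme. Suppose that for every $R$ as in \S\ref{sec-def} and every morphism $\Spec R\to S$, a generator of the ideal of $Z$ in $R$ has absolute value $\|x\|_A$. Then
\[
x^*\eta\cap[S_0]=\{c(N)\cap s(Z,S_0)\}_{\dim S-r}.
\]
\end{proposition}

\begin{proof}
If $Z=S_0$, then $x$ is a section of $\bar A$. It extends to a constant map $S\times\Aff^1\to\mathcal{P}$ over $\Aff^1$. Comparing the fibers at $1$ and $0$ gives $x^*\eta=c_r(N)$, as required.

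Otherwise let $S_1\to S_0$ be the normalized blow-up along $Z$, and let $D$ be the inverse image of $Z$. By the projection formula and the birational invariance of Segre classes, it suffices to show that
\begin{equation}\label{excess}
x^*\eta\cap[S_1]=\{c(N)\,c(\mathcal{O}(D))^{-1}\cap[D]\}_{\dim S-r}.
\end{equation}

We first divide by $\bar A$. Put $Q=G_S/\bar A$ and $\mathcal{Q}=\mathcal{P}/\bar A$. Then $\mathcal{Q}$ is the closed subscheme of $Q\times\Aff^1$ where $q-[u]\sigma q$ vanishes in $G_S/\bar B$. Its fiber at $u=0$ is $N$.

The map $\mathcal{P}\to\mathcal{Q}$ is a tower of torsors under line bundles. By (C1), the class $\tilde\eta$ therefore acts on the Chow groups of any perfect variety over $\mathcal{Q}$: pull back to the tower, apply $\tilde\eta$, and descend. This operation has the following properties.
\begin{itemize}
\item It is supported on $q=0$, and commutes with restriction to Cartier divisors.
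\item For a map that lifts to $\mathcal{P}$, it is the pullback of $\tilde\eta$.
\item Over $u=0$, it is the localized Euler class of the section $q$ of $N$.
\end{itemize}

Locally on $S_1$, let $f$ be an equation of $D$, and let $\xi_i$ be the Teichm\"uller coordinates of the image of $x$ in $Q$. By hypothesis, $\max|\xi_i|=|f|$ at every point with values in a perfect valuation ring of rank one. Taking divisorial valuations and using normality, we see that the $\xi_i/f$ are regular functions on the perfection of $S_1$. Taking curves through a given point that are not contained in $D$, we see that they have no common zero.

Let $\mathcal{S}\to\Aff^1$ be the deformation of $S_1$ to the normal cone of $D$. Locally it is the subscheme $vw=f$ of $S_1\times\Aff^2$, with $v$ the coordinate on the base. For $v\neq0$ put
\[
(q,u)=([v]^{-1}x,\;v^{p-1}).
\]
This lies in $\mathcal{Q}$ because $\sigma x=x$. The coordinates of $q$ are $w\,\xi_i/f$. So the map extends to a morphism from the perfection of $\mathcal{S}$ to $\mathcal{Q}$, and the locus $q=0$ is $\{w=0\}=D\times\Aff^1$.

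The class $\tilde\eta\cap[\mathcal{S}]\in\CH_*(D\times\Aff^1)$ has the same restriction to $v=1$ and $v=0$. At $v=1$ we get the left side of \eqref{excess}. The fiber at $v=0$ is the total space of $\mathcal{O}(D)|_D$. On it, $q$ is a nowhere vanishing linear map $\mathcal{O}(D)|_D\to N$. Its localized Euler class is $c_{r-1}(N/\mathcal{O}(D))\cap[D]$, which is the right side of \eqref{excess}.
\end{proof}

\section{The Fourier transform of special cycles}\label{sec-fourier}

We keep the notation of \S\ref{sec-univ}. Put $\Gamma'=\Lambda_1^\vee/\Lambda_2^\vee$ and $G'=\Gamma'\otimes W$. Choose $k\geq1$ with $p^k\Gamma=0$, and put
\[
K=p^{-k}W/W,\qquad C=p^{-k}\Zp/\Zp=\ker(1-\sigma:K\to K).
\]
The trace pairing induces a perfect $W$-bilinear pairing $G\times G'\to K$, which commutes with $\sigma$.

\subsection{Artin--Schreier--Witt covers}
We consider covers given by an equation $t-\sigma t=\lambda$, where $t\in K$ and $\lambda$ is a morphism to $K$. They are \'etale $C$-torsors. The \emph{$\psi$-part} of a Chow group or homology group of such a cover is the subspace on which translation by each $c\in C$ acts as $\psi(-c)$.

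If $\beta$ is a cycle on the base and $\lambda$ vanishes on its support, then
\[
\beta^\psi=\sum_{c\in C}\psi(c)\,\beta\times\{c\}
\]
lies in the $\psi$-part.

\begin{lemma}\label{vanish}
Let $\kappa$ be an algebraically closed field over $\F$. Let $U$ be a $W(\kappa)$-module of finite length, and let $\lambda:U\to K_\kappa$ be a nonzero linear map. Then translation by $p^{-1}\in C$ acts trivially on the Chow groups of the cover $t-\sigma t=\lambda$, and on its $\ell$-adic cohomology with compact supports. In particular, the $\psi$-part of its Chow groups is zero.
\end{lemma}

\begin{proof}
The image of $\lambda$ is $K_1=p^{-j}W(\kappa)/W(\kappa)$ for some $j\geq1$. The cover is a disjoint union of translates under $C$ of the part where $t\in K_1$. That part is a torsor over $K_1$ under the module $\ker\lambda$, so it is an affine space. It is stable under translation by $p^{-1}$. The groups in question have bases indexed by the connected components, and the lemma follows because $\psi(p^{-1})\neq1$.
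\end{proof}

\begin{lemma}\label{basic}
Let $U\subset G$ be a submodule of length $d$, with annihilator $U^\perp\subset G'$. On the cover $t-\sigma t=\langle g,h\rangle$ of $U\times G'$ we have
\[
([0]\times[G'])^\psi=(-1)^d\,([U]\times[U^\perp])^\psi\neq0
\]
in the Chow group.
\end{lemma}

\begin{proof}
Let $U_1\subset U_2$ be consecutive terms of a composition series of $U$. On $U_2\times U_1^\perp$ the pairing is $p^{-1}[\xi\xi']$, for suitable linear coordinates $\xi$ on $U_2/U_1$ and $\xi'$ on $U_1^\perp/U_2^\perp$. For $c\in C$, consider the closed subvariety of the cover defined over $U_2\times U_1^\perp$ by
\[
t=c+p^{-1}[\tau],\qquad\tau-\tau^p=\xi\xi' .
\]
The divisor of the function $\tau$ on it is
\[
[U_1]\times[U_1^\perp]\times\{c\}+[U_2]\times[U_2^\perp]\times\{c\}.
\]
Summing over $c$ with weights $\psi(c)$, and running through the composition series, gives the equality.

For the nonvanishing, identify $\mathbb{C}$ with $\overline{\mathbb{Q}}_\ell$. Apply Lemma \ref{vanish} to the fibers over $G'\smallsetminus U^\perp$. By the Leray spectral sequence, the Borel--Moore homology of that part of the cover has zero $\psi$-part. So the $\psi$-part of the Borel--Moore homology of the whole cover equals that of $U\times U^\perp\times C$. There the class of our cycle is nonzero.
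\end{proof}

\subsection{Comparison of two classes}\label{sec-compare}
Put
\[
A'=\sigma^{-1}B^\vee,\qquad B'=A^\vee .
\]
Then $A'\subset B'$, $\sigma A'\subset B'$ and $\Lambda_2^\vee\subset A'\subset B'\subset\Lambda_1^\vee$. Assume that $(A',B')$ is also a pair of rank $r$, and that these inclusions have flags. Then \S\ref{sec-univ} gives $\bar A'$, $\bar B'$, $P'$ and $\eta'$. Note that $\sigma\bar A'=\bar B^\perp$ and $\bar B'=\bar A^\perp$.

Consider the smooth perfect variety
\[
T=\{(\beta,h,t)\in(\bar B\times_SP')\times K:\;t-\sigma t=\langle\beta,\sigma h\rangle\}.
\]
We define two classes in $\CH^r(T)$.

On the support of $h^*\eta'$ we have $h\in\bar A'$, and hence $t\in C$. So we may put
\[
\Xi'=\psi(t)\cdot h^*\eta' .
\]

Let $\rho:\tilde T=P\times_{\bar B}T\to T$ be the $\Gamma$-torsor obtained by writing $\beta=g-\sigma g$. On $\tilde T$ we have
\begin{equation}\label{heis}
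(1-\sigma)\bigl(t-\langle g,h\rangle\bigr)=\langle g,\sigma h-h\rangle .
\end{equation}
On the support of $g^*\eta$ we have $g\in\bar A$. Since $\sigma h-h\in\bar A^\perp$, it follows that $t-\langle g,h\rangle\in C$ there. So we may put
\[
\Xi=\rho_*\bigl(\psi(t-\langle g,h\rangle)\cdot g^*\eta\bigr).
\]

\begin{proposition}\label{duality}
Let $b$ be the colength of $\Lambda_1$ in $B$. Then $\Xi=(-1)^rp^b\,\Xi'$ in $\CH^r(T)$.
\end{proposition}

\begin{proof}
We first show that the two classes are proportional. Let $[T]$ be the \'etale pullback of a fundamental class of $\bar B\times_S\bar B'$. Both $\Xi\cap[T]$ and $\Xi'\cap[T]$ lie in the $\psi$-part of $\CH_{\dim T-r}(T)$.

At a geometric point $h$ of $P'\smallsetminus\bar A'$, the linear form $\langle\cdot,\sigma h\rangle$ on $\bar B$ is nonzero. By Lemma \ref{vanish}, the Chow groups of the fiber $T_h$ have zero $\psi$-part. The same holds for the fiber over every scheme point, because our coefficients contain $\mathbb{Q}$.

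A class that vanishes on a generic fiber vanishes over a dense open subset of the base. So the localization sequence and noetherian induction show that the Chow groups of $T|_{P'\smallsetminus\bar A'}$ have zero $\psi$-part. Hence the $\psi$-part of $\CH_*(T)$ comes from
\[
T|_{\bar A'}=(\bar B\times_S\bar A')\times C .
\]
The variety $\bar B\times_S\bar A'$ is irreducible of dimension $\dim T-r$. So the $\psi$-part of the top Chow group of $T|_{\bar A'}$ is a line, and this line is spanned by the cycle defining $\Xi'\cap[T]$. By (C2) we get $\Xi=\gamma\,\Xi'$ for some $\gamma\in\mathbb{C}$.

To find $\gamma$ we restrict to a closed point of $S$. So assume $S=\Spec\F$, and use the classes of \S\ref{sec-quot}. Let $a=b-r$ be the length of $\bar A$, and let $l$ be the length of $G'$. By \eqref{eta},
\[
\Xi'\cap[T]=([\bar B]\times[\bar A'])^\psi,\qquad\Xi\cap[T]=j_*\bigl(([\bar A]\times[P'])^\psi\bigr),
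\]
where
\[
j(g,h,\tau)=(g-\sigma g,\;h,\;\tau+\langle g,h\rangle).
\]
We push both classes forward to the cover $H$ of $\bar B\times G'$ given by $t-\sigma t=\langle\beta,\sigma h\rangle$. It contains $T$ as a closed subvariety. There we compare each of them with $([0]\times[G'])^\psi$.

The substitution $h\mapsto\sigma h$ identifies $H$ with the cover of Lemma \ref{basic} for $U=\bar B$. By \eqref{frob} it carries $[G']$ to $p^l[G']$, and $[\bar A']$ to $p^{l-b}[\bar B^\perp]$. Therefore, in $\CH_*(H)$,
\begin{equation}\label{first}
([0]\times[G'])^\psi=(-1)^bp^b\;\Xi'\cap[T]\neq0 .
\end{equation}

Next let $H_1$ be the cover of $\bar A\times G'$ given by $\tau-\sigma\tau=\langle g,\sigma h-h\rangle$. It is the pullback of the cover of Lemma \ref{basic} for $U=\bar A$ along $\sigma-1:G'\to G'$. This map is an \'etale endomorphism of the usual model of $G'$, so it pulls $[G']$ back to $[G']$. It pulls $[\bar B']$ back to $[P']$. Therefore, in $\CH_*(H_1)$,
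\[
([0]\times[G'])^\psi=(-1)^a([\bar A]\times[P'])^\psi .
\]
By the computation \eqref{heis}, the formula for $j$ defines a morphism $H_1\to H$. It is finite, and it is the identity over $\{0\}\times G'$. Pushing forward gives
\begin{equation}\label{second}
([0]\times[G'])^\psi=(-1)^a\;\Xi\cap[T].
\end{equation}
Comparing \eqref{first} and \eqref{second}, we find $\gamma=(-1)^{b-a}p^b=(-1)^rp^b$.
\end{proof}

\begin{corollary}\label{finite}
For every $y\in\Gamma'$ we have, in $\CH^r(S)$,
\[
\sum_{x\in\Gamma}\psi(-\langle x,y\rangle)\,x^*\eta=(-1)^rp^b\,y^*\eta' .
\]
\end{corollary}

\begin{proof}
Pull back Proposition \ref{duality} along the section $(\beta,h,t)=(0,y,0)$ of $T$. Over this section, $\tilde T$ is the disjoint union of the sections $g=x$ with $x\in\Gamma$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\alpha=[Y_0]$ with $Y_0$ integral. Take
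\[
(A,B)=(M\cap\sigma^{-1}M,\;M).
\]
By Lemma \ref{lattices} this is a pair of rank $r$ with quotient $N$. By the same lemma,
\[
(A',B')=(\sigma^{-1}M',\;M'+\sigma^{-1}M')
\]
is a pair of rank $r$ with quotient $N'$. Since $Y$ is quasi-compact, there are constant lattices with $\Lambda_1\subset A$ and $B\subset\Lambda_2$. Then $\Z(x)$ is empty for $x\notin\Lambda_2$, and $\Z(y)$ is empty for $y\notin\Lambda_1^\vee$.

By Lemma \ref{flags}, all the flags needed in \S\ref{sec-compare} exist over a proper cover of $Y_0$. Choose a closed subvariety of this cover that is generically finite over $Y_0$, and apply de Jong's theorem \cite{dJ96}. We obtain a proper surjective morphism $\pi:S_0\to Y_0$, generically finite of some degree $\delta$, with $S_0$ smooth and connected. The flags exist over its perfection $S$.

Apply Proposition \ref{order} to $(X_1,X_2)$ and to $(X_2,X_1)$. It shows that the hypothesis of Proposition \ref{universal} holds for $\pi^{-1}\Z(x)$ with respect to $A$, and for $\pi^{-1}\Z(y)$ with respect to $A'$. Segre classes push forward with the factor $\delta$ \cite[Proposition 4.2]{Ful98}. Hence, for $x\in\Lambda_2$ and $y\in\Lambda_1^\vee$,
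\[
[\Z(x)]\cap\alpha=\delta^{-1}\pi_*(x^*\eta\cap[S_0]),\qquad[\Z(y)]\cap\alpha=\delta^{-1}\pi_*(y^*\eta'\cap[S_0]).
\]
In particular, $x\mapsto[\Z(x)]\cap\alpha$ is supported on $\Lambda_2$ and invariant under $\Lambda_1$.

If $y\notin\Lambda_1^\vee$, both sides of the theorem are therefore zero. If $y\in\Lambda_1^\vee$, the integral is $\vol(\Lambda_1)$ times a sum over $\Gamma$. Since $\Z(-x)=\Z(x)$ and $\vol(M)=p^b\vol(\Lambda_1)$, the theorem follows from Corollary \ref{finite}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-rz}]
Apply Theorem \ref{main} to the data of \S\ref{sec-cases}. For $m$-tuples, replace $X_1$ by $X_1^m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{weil}]
Put $\Phi(\mathbf{x})=[\Z(\mathbf{x})]\cap\alpha$. The scheme $\Z(\mathbf{x})$ depends only on the $\mathbb{Z}_{p^2}$-span of $\mathbf{x}$. It is empty unless the matrix $(\mathbf{x},\mathbf{x})$ is integral. By \eqref{segre}, the function $\Phi$ is therefore fixed by the $\Zp$-points of the Siegel parabolic subgroup.

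The determinant of $\V$ has valuation congruent to $r$ modulo $2$. One sees this by taking for the framing object a product of $r$ groups of signature $(1,0)$ and $s$ groups of signature $(0,1)$. So the Weil index of $\V$ is $(-1)^r$, and the Weyl element acts by $\Phi\mapsto(-1)^{rm}\widehat\Phi$. It fixes $\Phi$ by Theorem \ref{main-rz}(i). These elements generate $\mathrm{U}(m,m)(\Zp)$.

The displayed series is the theta series of $V$ attached to $\Phi\otimes\phi^p$. This is a Schwartz function with values in a finite-dimensional subspace of $\CH_*(Y)$. The second assertion follows from the classical modularity of theta series.
\end{proof}

\begin{proof}[Proof of Corollary \ref{span}]
Let $\lambda$ be a linear form on $\CH_*(Y)$ that kills $[\Z(u)]\cap\alpha$ for all $u$ of unit norm. We must show that the Schwartz function $f(x)=\lambda([\Z(x)]\cap\alpha)$ is zero.

It is supported on vectors whose norm lies in $p\Zp$, and $\widehat f=\pm f$. We conclude by the uncertainty principle of Li and Zhang \cite[\S8]{LZ22a}, whose argument is as follows. In the Weil representation of $\mathrm{SL}_2(\Qp)$, or of its double cover, $f$ is fixed by the upper and lower unipotent matrices with entry in $p^{-1}\Zp$. These matrices generate $\mathrm{SL}_2(\Qp)$. So the line spanned by $f$ is stable, and $f$ is fixed because the group is perfect. Thus $f$ is supported on the null cone. The null cone has empty interior, so $f=0$.
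\end{proof}

\end{document}
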